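# Recognizing buildings from one orbit at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a group act geometrically on a proper CAT(0) space $X$. We show that if one orbit closure in the boundary is discrete in the Tits metric, then the Tits boundary is a spherical building or a spherical join. If $X$ contains no 4-flat, the same holds whenever the action on the boundary is not minimal. Among irreducible geodesically complete spaces, this characterizes symmetric spaces and Euclidean buildings of higher rank.

## 0 Introduction

Buildings can be recognized from their metric. Charney and Lytchak [CL] did this for complexes of constant curvature whose geodesics extend in a discrete set of directions. Lytchak [L] and Leeb [Le] gave criteria which need no cell structure. Such theorems supply the last step in much of the work on the Rank Rigidity Conjecture of Ballmann and Buyalo [BBu]. In its cocompact form, the conjecture concerns a proper, geodesically complete CAT(0) space with a geometric (properly discontinuous and cocompact) group action. It says that either some periodic geodesic bounds no flat half-plane, or the space is a product, a symmetric space or a Euclidean building.

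Lytchak's criterion requires extendible geodesics in the boundary and control of all antipodes of a subset. A group action gives much less, namely closed invariant subsets of the boundary. We show that one such subset can be enough.

**Theorem.** *Let $\Gamma$ act geometrically on a proper CAT(0) space $X$ which contains a 2-flat. If the closure of some orbit in $\partial X$ is discrete in the Tits metric, then the Tits boundary is a spherical building or a spherical join.*

When the Tits boundary has dimension at most two, no discreteness is needed.

**Theorem.** *Let $\Gamma$ act geometrically on a proper CAT(0) space $X$ which contains a 2-flat but no 4-flat. If $\Gamma$ does not act minimally on $\partial X$, then the Tits boundary is a spherical building or a spherical join.*

If $X$ is geodesically complete, it follows in both cases that $X$ is a product, a symmetric space or a Euclidean building. In an irreducible symmetric space or Euclidean building of higher rank every orbit closure is discrete, so the first theorem is an exact characterization in every rank. The second covers spaces of dimension three, polyhedral or not. Neither assumes a periodic flat, the duality condition, or a bound on the Tits diameter.

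The closest earlier results concern one-dimensional Tits boundaries. Ricks [R1] proved the second theorem there when the diameter is $\pi$, and Stadler [S2] removed that assumption and settled the conjecture for spaces without 3-flats. In higher dimensions, Stadler [S1] proved rigidity when every geodesic lies in a $k$-flat, $k\ge2$, and some periodic $k$-flat bounds no flat half-space. Other known cases include three-dimensional Euclidean polyhedra [BB2] and cube complexes [CS]. Our basic tools are the limit operators of Guralnik and Swenson [GS].

We do not prove the full conjecture. Minimal actions are not treated, nor are spaces with 4-flats in which no orbit closure is discrete.

The main obstacle is visible in the complete graph on four vertices with edges of length $2\pi/3$. It is CAT(1) and its vertex set is discrete, but it is not a building. We exclude such boundaries, in all dimensions, by choosing a parallel set in $X$ which cannot be enlarged. This is in the spirit of the choice of a most complicated flat in [CL].

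Sections 1 and 2 contain background. Sections 3 to 6 treat discrete minimal sets, Section 7 finds such a set in low dimensions, and Section 8 assembles the main theorems.

## 1 Buildings

We refer to [BH] for CAT($\kappa$) spaces and to [KL] for buildings. Dimension means the geometric dimension of [K].

In a CAT(1) space we truncate distances at $\pi$ and write them $|\xi,\zeta|$. Points at distance $\pi$ are *antipodes*. For antipodes $\xi,\eta$ put
$$\Sigma(\xi,\eta)=\{v: |\xi,v|+|v,\eta|=\pi\}.$$
By the lune lemma [BB1], this is a spherical suspension with poles $\xi,\eta$. In particular, two geodesics from $\xi$ to $\eta$ with a common initial segment coincide.

**Theorem 1.1** (Lytchak [L]). *Let $Y$ be a CAT(1) space of finite dimension $k$ in which every point lies in an isometric copy of $\mathbb S^k$. Suppose a nonempty proper closed subset contains all antipodes of its points. Then $Y$ is a spherical building or a spherical join.*

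In [L] the space is assumed geodesically complete. This follows from the first hypothesis [BL].

**Theorem 1.2** ([BH, II.9.24], [Le]). *Let $X$ be a proper, geodesically complete CAT(0) space. If its Tits boundary is a spherical join, then $X$ is a product. If it is an irreducible spherical building of positive dimension, then $X$ is a symmetric space or a Euclidean building.*

## 2 Metrics at infinity

From now on, $\Gamma$ acts geometrically on a proper CAT(0) space $X$, and $Y=\partial X$ carries the angular metric. Closedness and convergence refer to the cone topology, for which the metric is lower semicontinuous. Let $n\geq2$ be the largest dimension of a flat. Then $\dim Y=n-1$ [K].

A *sphere* is an isometric copy of $\mathbb S^{n-1}$ in $Y$. Every sphere bounds a flat [Le, Proposition 2.1]. We regard a sphere $S$ as the unit sphere of a Euclidean space $V$, so that $-v$ makes sense for $v\in S$. Put $\langle\xi,\zeta\rangle=\cos|\xi,\zeta|$. Since Busemann functions are convex, $\langle\xi,\cdot\rangle$ extends to a concave, positively homogeneous function on $V$.

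If a line joins $\xi$ to $\eta$, the boundary of its parallel set $P(\xi,\eta)$ is $\Sigma(\xi,\eta)$. More generally, a subsphere $s\subset S$ bounds a flat, whose parallel set has a boundary of the form $J(s)=s*Z$. A point $\xi$ lies in $J(s)$ once it lies in $\Sigma(a,-a)$ for all $a$ in a set spanning $s$. Indeed, concavity then makes $\langle\xi,\cdot\rangle$ linear on the span, and the parallel set of a flat is the intersection of those of its coordinate axes. For dimension reasons, $J(S)=S$.

Suppose a neighborhood of $\eta$ in $S$ lies in $\Sigma(\eta,\xi)$. The geodesics from $\eta$ to $\xi$ through this neighborhood form a sphere, which contains $S\cap\Sigma(\eta,\xi)$. We say that it is *spanned* by the neighborhood and $\xi$.

An *invariant set* will mean a nonempty, closed, $\Gamma$-invariant subset $B$ of $Y$. It is *minimal* if it contains no other. Put
$$\rho_B(\xi)=\min_{b\in B}|\xi,b|,\qquad \sigma_B(\xi)=\sup_{b\in B}|\xi,b|.$$
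These functions are invariant and lower semicontinuous, hence constant on minimal sets.

A *limit map* is a pointwise limit $T:Y\to Y$ of elements of $\Gamma$. Limit maps are closed under composition. They are 1-Lipschitz, carry each invariant set into itself, and do not increase $\rho_B$ or $\sigma_B$.

Let $c$ be a ray to $\xi$, let $t_j\to\infty$, and choose $\gamma_j\in\Gamma$ with $\gamma_jc(t_j)$ bounded. Along an ultrafilter, the $\gamma_j$ converge to a limit map $T$, and the rays $\gamma_jc$ converge to a line from some point $\hat\xi$ to $T\xi$. We say that $T$ *pulls from* $\xi$.

**Lemma 2.1** ([GS], [PS]). *Suppose $T=\lim\gamma_j$ pulls from $\xi$.*

1. *For all $\zeta$, we have $|T\xi,T\zeta|=|\xi,\zeta|$ and $T\zeta\in\Sigma(T\xi,\hat\xi)$. In particular, $T$ sends all antipodes of $\xi$ to $\hat\xi$.*
2. *If a line joins $\eta$ to $\xi$, then on $\Sigma(\eta,\xi)$ the map $T$ is induced by an isometric embedding $P(\eta,\xi)\to X$. In particular, $T$ is isometric on every sphere containing $\xi$.*
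3. *For all $\zeta$, we have $|\lim\gamma_j^{-1}\zeta,\xi|\le\pi-|\zeta,\hat\xi|$.*

The embedding in (2) is the limit of $\gamma_j$ preceded by translation by $t_j$ along the line. Part (3) is the $\pi$-convergence theorem.

The isometric embeddings $\mathbb R^n\to X$, taken modulo $\Gamma$, form a compact metrizable space on which $\mathbb R^n$ acts by translations. Call a flat, and its sphere, *recurrent* if it lies in a minimal set for this action. If $f'=\lim\gamma_jf(p_j+\cdot)$, then $\lim\gamma_j$ maps the sphere of $f$ to that of $f'$, respecting parametrizations. So for an invariant set $B$ we have $f^{-1}(B)\subset f'^{-1}(B)$. It follows that the subset $f^{-1}(B)$ of $\mathbb S^{n-1}$ is the same for all $f$ in a minimal set of flats.

The next lemma is a form of the folding lemma of [GS].

**Lemma 2.2.** *Let $S$ be a sphere and $v\in S$. There is a limit map $T$ which maps $S$ isometrically onto a recurrent sphere $S'$, maps $Y$ into $S'$, and satisfies $|T\xi,Tv|=|\xi,v|$ for all $\xi$. We may replace $S'$ by any sphere from the same minimal set of flats. If $S$ is recurrent, we may take $T$ to be a retraction onto $S$.*

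*Proof.* Choose an orthonormal basis $v=e_1,\dots,e_n$. Pull from $e_1$ along a ray in the flat, then from $e_2$ along a ray in the limit flat, and so on. Each step is 1-Lipschitz and is isometric on the current sphere. So it preserves the relations $\xi\in\Sigma(e_i,-e_i)$ obtained earlier, and the corresponding distances $|\xi,e_i|$. The composite therefore maps $Y$ into the last sphere. Finally, pass to a limit of translates in a minimal set of flats. If the first flat was recurrent, we can return to it. ∎

We call $T$ a *folding at* $v$. For $v$ in a recurrent sphere $S$, it shows that $\rho_B(v)$ and $\sigma_B(v)$ are attained on $B\cap S$.

A point $u\in S$ is a *shadow* of $\xi$ on $S$ if $-u$ is an antipode of $\xi$. Let $\Pi(\xi)$ be the set of shadows. Then
$$|\xi,v|=\max_{u\in\Pi(\xi)}|u,v|\qquad(v\in S).$$
The triangle inequality gives $\ge$. If $T$ is a folding at $v$, the point $u\in S$ with $Tu=T\xi$ is a shadow which gives equality. A shadow attaining the maximum is *active at* $v$.

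Taking $v=-u$ shows that every shadow arises from a folding. Hence if $S$ is recurrent and $\xi$ lies in an invariant set $B$, then $\Pi(\xi)\subset B\cap S$.

**Lemma 2.3.** *Suppose $\xi$ has finitely many shadows on $S$, and $T$ pulls from $v\in S$. Then the shadows of $T\xi$ on $TS$ are the images of the shadows of $\xi$ which are active at $v$.*

*Proof.* If $Tu$ is a shadow of $T\xi$, then $u$ is a shadow of $\xi$ because $T$ is 1-Lipschitz. It is active at $v$ because $T\xi\in\Sigma(Tv,-Tv)$.

Conversely, let $u$ be active at $v$. By finiteness, a neighborhood of $-u$ lies in $\Sigma(-u,\xi)$. The sphere which it spans with $\xi$ contains $v$, so $T$ is isometric on it. Thus $T\xi$ is an antipode of $T(-u)$. ∎

**Lemma 2.4.** *Let $M,M'$ be minimal sets with $\sup\{|m,m'|:m\in M,\ m'\in M'\}=\pi$. Then $\rho_M+\sigma_{M'}=\pi=\rho_{M'}+\sigma_M$ on $Y$. In particular, all antipodes of points of $M$ lie in $M'$, and vice versa.*

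*Proof.* We have $\sigma_{M'}=\pi$ on $M$ and $\sigma_M=\pi$ on $M'$, so both sums are at least $\pi$. Pull from a point $\xi$. By Lemma 2.1(1), $\rho_{M'}(\hat\xi)\le\pi-\sigma_{M'}(\xi)$, and hence $\sigma_M(\hat\xi)\ge\sigma_{M'}(\xi)$. By Lemma 2.1(3), $\rho_M(\xi)\le\pi-\sigma_M(\hat\xi)$. This proves the first identity, and the second is symmetric. ∎

The last statement also appears in [R1]. The next lemma is essentially due to Ricks [R2].

**Lemma 2.5.** *If $Y$ is not a join, then $\sigma_B>\pi/2$ everywhere, for every invariant set $B$. Hence, for recurrent $S$, the set $B\cap S$ lies in no closed hemisphere.*

*Proof.* By [R2, Theorem C], if $Y$ is not a join, no invariant set meets a sphere inside a proper subsphere. Suppose $A=\{\sigma_B\le\pi/2\}$ is nonempty. It is an invariant set, and so is $A'=\{\sigma_A\le\pi/2\}\supset B$.

On a recurrent sphere $S$, the sets $A$ and $A'$ cut out a convex cone and its dual. The first cone spans $V$ and is not $V$, so it is not a subspace and meets its dual. Thus $A\cap A'$ is an invariant set of diameter at most $\pi/2$. Its trace on $S$, and therefore the set itself, has radius less than $\pi/2$. Its circumcenter is then a one-point invariant set, a contradiction. ∎

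## 3 Discrete minimal sets

**Theorem 3.1.** *Suppose that for some minimal set $M$ and some recurrent sphere $S$, the set $M\cap S$ has an isolated point. Then $Y$ is a spherical building or a spherical join.*

The proof occupies Sections 3 to 6, where we assume that $Y$ is not a join. The goal is to find an antipode of a point of $M$ which again lies in a minimal set. We begin by improving $M$.

**Lemma 3.2.** *There is $d>0$ such that distinct points of $M$ have distance at least $d$.*

*Proof.* Let $m\in M\cap S$ have distance at least $d$ from the other points of $M\cap S$. Let $U$ be the open ball of radius $d/2$ about $-m$ in $S$. Then $\sigma_M(v)=|m,v|$ for $v\in U$.

Let $\xi\in M$ be so close to $m$ that $|\xi,-m|>\pi-d$. Its shadows lie in $M\cap S$, so $m$ is one of them. Hence $U$ and $\xi$ span a sphere $S'$, and $|\xi,v|=\sigma_M(v)$ on $U$.

Suppose $\xi'\in M$ and $0<|\xi,\xi'|<d$. Let $u$ be a shadow of $\xi'$ on $S'$ which is active at $\xi$. Then $|u,\xi|=|\xi',\xi|$, and $|u,v|\le|\xi',v|\le|\xi,v|$ for $v\in U$. This fails just beyond the midpoint of the segment from $-m$ to $-u$. So no other point of $M$ is closer than $d$ to $\xi$. By minimality, every point of $M$ has a translate which can serve as $\xi$. ∎

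**Lemma 3.3.** *We may assume that some limit map sends $M$ to a single point.*

*Proof.* Fix a retraction $T_0:Y\to S$ as in Lemma 2.2. Consider the sets $T(M)$, for limit maps $T$ with image in $S$. They lie in the finite set $M\cap S$. Choose one, $A=T(M)$, with least cardinality and, subject to that, least sum of pairwise distances. Every limit map $T'$ is isometric on $A$, since otherwise $T_0T'T$ would do better. Let $z=\sum_{a\in A}a\in V$.

Suppose $z=0$. Given $v\in Y$, let $T'$ pull from $v$. The points $T_0T'a$ also have sum zero, so
$$-\sum_a\langle a,v\rangle=\sum_a\langle T'a,\hat v\rangle\le\sum_a\langle T_0T'a,T_0\hat v\rangle=0.$$
For a fixed $a\in A$, concavity now gives $\langle v,-a\rangle\ge\sum_{a'\ne a}\langle v,a'\rangle\ge-\langle v,a\rangle$. So $Y=\Sigma(a,-a)$ is a join, contrary to assumption.

Thus $z\neq0$. Put $\zeta=z/|z|$. If $\phi$ is a limit map with image in $S$, then
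$$\Big\langle\phi\zeta,\sum\phi a\Big\rangle\ge|z|=\Big|\sum\phi a\Big|,$$
so $\phi\zeta=\sum\phi a/|z|$.

The orbit closure $M_1$ of $\zeta$ consists of the points $T'\zeta$. Since $TT'$ permutes $A$, we get $T(M_1)=\{\zeta\}$, and in particular $M_1$ is minimal. A point of $M_1\cap S$ has the form $T_0T'\zeta$, so it is the normalized sum of a subset of $M\cap S$. Hence $M_1\cap S$ is finite, and we replace $M$ by $M_1$. ∎

Let $\mathcal O$ be the set of points $\eta$ which lie in a sphere together with an antipode from $M$. For $\eta\in Y$ put
$$N(\eta)=\bigcap\{\Sigma(\eta,\xi):\xi\in M,\ |\xi,\eta|=\pi\}.$$

**Lemma 3.4.** *Let $S$ be a sphere, $m\in M\cap S$ and $\eta=-m$.*

1. *If $\xi\in M$ and $|\xi,\eta|>\pi-d$, then $\xi$ is an antipode of $\eta$.*
2. *The open ball of radius $d/2$ about $\eta$ in $S$ lies in $N(\eta)$. Hence it spans a sphere with each antipode $\xi\in M$ of $\eta$, and a line joins $\eta$ to $\xi$.*
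3. *If $\eta_j\in\mathcal O$, $v_j\in N(\eta_j)$, $\eta_j\to\eta'$ and $v_j\to v'$, then $v'\in N(\eta')$. In particular, $N(\eta)$ is closed, and $TN(\eta)\subset N(T\eta)$ for every limit map $T$.*

*Proof.* For (1), fold at $\eta$. Then $|\xi,\eta|=\pi-|T\xi,Tm|$, and Lemma 3.2 applies.

For (2), let $\xi\in M$ be an antipode of $\eta$, let $t=|v,\eta|<d/2$, and fold at $v$. We have $|T\xi,Tv|=|\xi,v|\ge\pi-t$, so $|T\xi,Tm|\le2t<d$. Hence $T\xi=Tm$ and $|\xi,v|=\pi-t$.

For (3), let $\xi\in M$ be an antipode of $\eta'$. By (1), it is an antipode of $\eta_j$ for large $j$. So $|\xi,v_j|+|v_j,\eta_j|=\pi$, and we pass to the limit. ∎

## 4 Parallel sets

In this section we use the properness of $X$ to find points $\eta$ for which $N(\eta)$ is as large as possible.

**Proposition 4.1.** *There is a nonempty $\Gamma$-invariant subset of $\mathcal O$, whose points we call* full, *with the following property. If $\eta$ is full, $m\in M$ is an antipode of $\eta$, and $T$ pulls from $m$, then $T\eta$ is full and $TN(\eta)=N(T\eta)$.*

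We need two facts about convex sets; compare [CM, Proposition 3.6]. Let $N\subset Y$ lie in no closed ball of radius $\pi/2$. A *hull* of $N$ is a closed convex subset of $X$ which is minimal subject to having $N$ in its boundary.

(a) Every closed convex set with $N$ in its boundary contains a hull. Otherwise some chain of such sets has empty intersection. The projections of a base point to these sets then accumulate at a point of $Y$ within $\pi/2$ of all of $N$.

(b) Let $C$ be a hull, and let $C'$ be closed and convex with $N\subset\partial C'$. The distance to $C'$ is constant on $C$, because its nonempty sublevel sets in $C$ have $N$ in their boundary. By [BH, II.2.12], projection to $C'$ embeds $C$ isometrically and is the identity at infinity. It is onto if $C'$ is a hull.

*Proof of Proposition 4.1.* Let $\eta\in\mathcal O$ and let $m\in M$ be an antipode. By Lemma 3.4(2), $N(\eta)\cup\{m\}$ contains $m$ and a neighborhood of $-m$ in some sphere. Taking shadows on that sphere shows that the set lies in no ball of radius $\pi/2$.

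A *piece* is a tuple $p=(\eta,m,C,x)$, where $C\subset P(\eta,m)$ is a hull of $N(\eta)\cup\{m\}$ and $x\in C$. The boundary of $C$ contains the sphere just mentioned, so $C$ contains a flat bounded by it. Write $p\le p'$ if some isometric embedding $C\to C'$ sends $x,\eta,m$ to $x',\eta',m'$ and $N(\eta)$ into $N(\eta')$.

*Step 1: measuring pieces.* Let $c_v$ be the ray from $x$ to $v$, and metrize the cone topology by
$$\delta_x(v,w)=\sum_{k\ge1}2^{-k}\min\{1,d_X(c_v(k),c_w(k))\}.$$
Let $n_i(p)$ be the largest size of a $1/i$-separated subset of $(N(\eta),\delta_x)$. By properness and cocompactness, $n_i(p)\le b_i$ for constants $b_i$ independent of $p$. Put $\kappa(p)=\sum_i2^{-i}n_i(p)/b_i$.

If $p\le p'$, then $\kappa(p)\le\kappa(p')$. Equality forces the embedding to map $N(\eta)$ onto $N(\eta')$. Indeed, the image is compact, so a point outside it could be added to a largest $1/i$-separated subset for large $i$.

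*Step 2: increasing sequences have upper bounds.* Let $p_1\le p_2\le\cdots$. After translating by $\Gamma$, the points $x_j$ are bounded. Along a subsequence of $j$, the composite embeddings $C_i\to C_j\subset X$ converge to compatible embeddings $\phi_i:C_i\to X$.

Put $\eta=\phi_i(\eta_i)$ and $m=\phi_i(m_i)$. Then $m\in M$, and $\eta\in\mathcal O$ because of the flat in $C_1$. By Lemma 3.4(3), $\phi_iN(\eta_i)\subset N(\eta)$. Let $C\subset P(\eta,m)$ be a hull of $N(\eta)\cup\{m\}$. By (b), projection embeds each $\phi_i(C_i)$ isometrically in $C$. This gives a piece above all the $p_i$.

Now choose the sequence so that $\kappa(p_{j+1})\ge\sup\{\kappa(p):p\ge p_j\}-1/j$. An upper bound is then *maximal*, in the sense that $\kappa$ is constant on the pieces above it. Every piece above a maximal one is maximal. Call $\eta$ full if it belongs to a maximal piece.

*Step 3: changing the antipode.* Let $(\eta,m_0,C_0,x_0)$ be maximal, and let $m\in M$ be any antipode of $\eta$. Choose a hull $C\subset P(\eta,m)$ of $N(\eta)\cup\{m\}$. Pulling from $\eta$ identifies $m_0$ with $m$, so it embeds $C_0$ and $C$ isometrically as hulls of one and the same set. By (b), there is an isometry $C_0\to C$ which fixes $N(\eta)$ pointwise and sends $m_0$ to $m$. Hence some piece $(\eta,m,C,x)$ is maximal.

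Let $T$ pull from $m$. Then $T\eta\in\mathcal O$, and $T$ embeds $C$ as a hull of a subset of $N(T\eta)\cup\{Tm\}$. Projecting to a hull of the latter set gives a piece above $(\eta,m,C,x)$. By maximality and Step 1, $T\eta$ is full and $TN(\eta)=N(T\eta)$. ∎

**Corollary 4.2.**

1. *If $\eta_0$ is full, every finite subset of $M$ has a common antipode in $\Gamma\eta_0$.*
2. *Let $\eta_1,\eta_2$ be full, with a common antipode $m\in M$, and let $T$ pull from $m$. Then $TN(\eta_1)=TN(\eta_2)$. If $S$ is a sphere containing $\eta_1$ and $m$, there is an isometric embedding $\iota:S\to\Sigma(\eta_2,m)$ with $T\iota=T$ and $\iota(N(\eta_1)\cap S)\subset N(\eta_2)$.*

*Proof.* By Lemma 3.3 and minimality, some element of $\Gamma$ moves the finite set arbitrarily close to a given antipode of $\eta_0$ in $M$. So (1) follows from Lemma 3.4(1).

In (2), $T\eta_1=T\eta_2$, and Proposition 4.1 gives the first claim. The map $T$ is isometric on both suspensions $\Sigma(\eta_i,m)$. The image of the second contains $TN(\eta_1)$, hence a neighborhood of $T\eta_1$ in $TS$, hence all of $TS$. Define $\iota$ by $T\iota=T$. ∎

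## 5 Reflections

Let $S$ be a recurrent sphere, and write $M_S=M\cap S$. For $m\in M_S$ put
$$D(m)=\{v\in S:|v,m|\ge|v,m'|\text{ for all }m'\in M_S\}.$$
Thus $-D(m)$ is the Voronoi cell of $m$.

**Theorem 5.1.** *For $m\in M_S$, the set $M_S$ is the orbit of $m$ under the group generated by the reflections in the facets of $D(m)$. All the cells are congruent, and the points of $M_S$ have sum zero.*

The statement depends only on the minimal set of flats containing $S$, so we may choose $S$ conveniently. In such a minimal set, the nonwandering set of the flow in any given direction is closed, nonempty and $\mathbb R^n$-invariant, so it is everything. The points which are recurrent for this flow therefore form a residual set.

Hence we can choose the flat to be recurrent in finitely many prescribed directions. We prescribe the points of $M_S$ and one relative interior point of each facet of each $D(m)$, and call the resulting sphere *special*. For each prescribed direction $v$, some map pulling from $v$ fixes $S$ pointwise.

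In a special sphere, $-m$ is full for every $m\in M_S$. Indeed, $m$ has a full antipode, and a map which pulls from $m$ and fixes $S$ sends that antipode to $-m$.

**Lemma 5.2.** *If $S$ is special and $m\in M_S$, then $N(-m)\cap S=D(m)$.*

*Proof.* If $v\in D(m)$, then every $\xi\in M$ satisfies $|\xi,v|\le\sigma_M(v)=\pi-|v,-m|$. So $v\in N(-m)$.

Conversely, let $v\in N(-m)\cap S$ and $m'\in M_S$. Choose a full common antipode $\eta$ of $m$ and $m'$. Let $T$ and $\iota$ be given by Corollary 4.2(2) for $\eta_1=-m$ and $\eta_2=\eta$. Since $\iota v\in N(\eta)$,
$$|m,v|=\pi-|\iota v,\eta|=|m',\iota v|\ge|Tm',Tv|=|m',v|.$$
So $v\in D(m)$. ∎

*Proof of Theorem 5.1.* Let $S$ be special. Suppose $D(m)$ and $D(m')$ share a facet, and let $r$ be the reflection in it, so that $rm=m'$. We show that $rD(m)=D(m')$.

If $\xi\in M$ has $m$ as a shadow, then $S\cap\Sigma(-m,\xi)$ is cut out by the bisectors between $m$ and the other shadows of $\xi$. By Lemma 5.2, $D(m)$ is the intersection of these sets. The given facet must lie in one of the bisectors, so some $\xi\in M$ has both $m$ and $m'$ as shadows. Pull from the prescribed point of the facet, fixing $S$. By Lemma 2.3, we obtain $\xi'\in M$ whose only shadows are $m$ and $m'$.

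The mirror of $r$ divides $S$ into hemispheres $H\ni-m$ and $H'\ni-m'$. They lie in $\Sigma(-m,\xi')$ and $\Sigma(-m',\xi')$ respectively. The spheres which they span with $\xi'$ are $H\cup H''$ and $H'\cup H''$, where $H''$ is the union of the segments from $\xi'$ to the mirror.

Let $T$ pull from $\xi'$. The two spheres agree near $\xi'$, so $T$ maps them isometrically onto the same sphere. Hence $Trv=Tv$ for $v\in H$. By Corollary 4.2(2), $TN(-m)=TN(-m')$, and $T$ is injective on $\Sigma(-m',\xi')$. Since $D(m)\subset H$, it follows that
$$rD(m)\subset N(-m')\cap S=D(m').$$
By symmetry, equality holds.

Let $W$ be generated by the reflections in the facets of $D(m)$. Induction on word length gives $wm\in M_S$ and $wD(m)=D(wm)$ for all $w\in W$. These cells are closed under adjacency, so $M_S=Wm$. The sum of the points of $M_S$ is fixed by $W$. If it were nonzero, $M_S$ would lie in an open hemisphere, contrary to Lemma 2.5. ∎

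We can now show that spheres branch only along mirrors of $M$.

**Lemma 5.3.** *Let $S$ be recurrent, and suppose a different sphere contains a hemisphere $H_1$ of $S$. Then the reflection in $\partial H_1$ preserves $M_S$.*

*Proof.* Write the two spheres as $S=H_1\cup H_2$ and $H_1\cup H_3$, and let $y_i$ be the pole of $H_i$. We have $J(\partial H_1)=\partial H_1*Z$ with $\dim Z=0$, so the $y_i$ are pairwise antipodal. Write the interior points of $H_i$ as $(a,t)_i$, where $a$ is the component in the span of $\partial H_1$ and $t>0$.

Fold $H_1\cup H_3$ at $y_3$ onto a recurrent sphere. The folding $T$ sends $y_1$ and $y_2$ to the same point, so $T(a,t)_1=T(a,t)_2$. Put
$$A_i=\{(a,t):(a,t)_i\in M\},\qquad A_i'=\{(a,t):T(a,t)_i\in M\}.$$
Then $A_1\cup A_2\subset A_1'$.

Suppose $(a,t)\in A_3'$. For $i=1,2$, the function $\sigma_M$ equals $\pi$ at $T(-a,t)_i$, hence also at $(-a,t)_i$. As $S$ is recurrent, the opposite point in $S$ lies in $M$. Thus $A'_3\subset A_1\cap A_2$.

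By Theorem 5.1 for the image sphere, the sum of $t$ over $A_3'$ equals its sum over $A_1'$. So all the inclusions are equalities, and $A_1=A_2$. ∎

## 6 Antipodes

Fix a special sphere $S$ for which $M_S$ has the least cardinality among all recurrent spheres.

**Lemma 6.1.** *Let $\eta$ be a full antipode of $m\in M_S$. Then the Voronoi cell $-D(m)$ lies in $\Sigma(\eta,m)$.*

*Proof.* Apply Corollary 4.2(2) to $-m$ and $\eta$. We get an isometry $\iota$ of $S$ onto a sphere $S'\subset\Sigma(\eta,m)$, with $\iota m=m$ and $\iota D(m)\subset N(\eta)$. We will show that $\iota$ fixes the Voronoi cell pointwise.

First, we claim that every shadow $u$ on $S'$ of a point $\xi\in M$ lies in $\iota M_S$. Let $T'$ fold $S'$ at $-u$ onto a special sphere $S''$. Then $T'u=T'\xi\in M$. By Lemmas 3.4(3) and 5.2, $T'\iota D(m)$ lies in the cell $D(T'm)$ of $S''$. By Theorem 5.1 and the choice of $S$, that cell has no more volume than $D(m)$. So the two coincide, and Theorem 5.1 gives $M_{S''}=T'\iota M_S$. This proves the claim. In particular, Lemma 2.3 applies to points of $M$ and the sphere $S'$.

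Let $m'\in M_S$, and let $T$ be the map pulling from $m$ which defines $\iota$. The point $Tm'$ lies in $TS=TS'$, so it is its own only shadow there. By Lemma 2.3, $\iota m'$ is the only shadow of $m'$ on $S'$ which is active at $m$. Hence
$$Q_{m'}=\{v\in S:|m',\iota v|=|m',v|\}$$
is a convex polyhedron with $m$ in its interior. So is the intersection $Q$ of the $Q_{m'}$.

By Lemma 2.5, any $v\in Q$ can be written as $\sum\lambda_{m'}m'$ with $\lambda_{m'}\ge0$. Concavity gives
$$\langle\iota v,v\rangle\ge\sum\lambda_{m'}\langle\iota v,m'\rangle=\sum\lambda_{m'}\langle v,m'\rangle=1.$$
Thus $\iota$ fixes $Q$ pointwise.

Let $v$ be a relative interior point of a facet of $Q$. Some $m'\in M_S$ has two shadows on $S'$ which are active at $v$. Let $T_v$ pull from $v$ along a ray in the recurrent flat bounded by $S$. The spheres $T_vS$ and $T_vS'$ share the hemisphere swept out by the geodesics from $T_vv$ to $\hat v$ which start in $T_vQ$. They are different, since $T_vm'\in T_vS$ has two shadows on $T_vS'$ by Lemma 2.3.

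By Lemma 5.3, the reflection in the facet preserves $M_S$. It moves $m$, so the Voronoi cell of $m$ lies on the same side of the facet as $m$. This holds for every facet, so $-D(m)\subset Q\subset S'$. ∎

**Lemma 6.2.** *There is a minimal set $M'$ with $M'\cap S\subset-M_S$.*

*Proof.* Let $\eta_0$ be full. We claim that every $\eta\in\Gamma\eta_0$ satisfies
$$|\eta,v|\le\pi-\rho_M(v)\qquad(v\in S).\tag{$*$}$$
If $\eta$ is an antipode of every point of $M_S$, this follows from Lemma 6.1, since the Voronoi cells cover $S$.

In general, let $T=\lim\gamma_j$ pull from $\eta$. As $\eta$ has an antipode in $M$, we have $\hat\eta\in M$. Choose a common antipode $\eta_1\in\Gamma\eta_0$ of $\hat\eta$ and the points of $TM_S$. By Lemma 2.1(3), $\gamma_j^{-1}\eta_1\to\eta$. By Lemma 3.4(1), $\gamma_j^{-1}\eta_1$ is an antipode of every point of $M_S$ for almost all $j$. So $(*)$ holds for $\eta$ by semicontinuity.

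For the same reason, $(*)$ holds on the closure of $\Gamma\eta_0$. Let $M'$ be a minimal set in that closure. For $u\in M'\cap S$, taking $v=-u$ gives $-u\in M$. ∎

The set $M'\cap S$ is nonempty by Lemma 2.2, so Lemma 2.4 applies to $M$ and $M'$. It has two further consequences.

- We have $\rho_M=\pi-\sigma_{M'}<\pi/2$, by Lemma 2.5.
- If $b\in M$ is a nearest point of $M$ to $\xi$, then $\xi\in\Sigma(b,b')$ for every antipode $b'$ of $b$. Indeed, $|\xi,b'|\le\sigma_{M'}(\xi)=\pi-|\xi,b|$.

In the rest of this section, $S$ denotes an arbitrary sphere.

**Lemma 6.3.** *If $a\in M\cap S$, there is a 1-Lipschitz retraction $R_a:Y\to\Sigma(a,-a)$ with $R_aM\subset M$.*

*Proof.* The open ball of radius $d/2$ about $a$ lies in $\Sigma(a,-a)$. If $0<|a,\xi|<\pi$, there is therefore a unique geodesic from $a$ to $-a$ which begins like the segment $a\xi$. Let $R_a\xi$ be its point at distance $|a,\xi|$ from $a$. Fix $a$, and send all antipodes of $a$ to $-a$. The CAT(1) inequality and the lune lemma show that $R_a$ is 1-Lipschitz.

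Let $b\in M\setminus\{a\}$. If $b$ is an antipode of $a$, then $M=M'$ and $R_ab=-a\in M$. Otherwise, let $u$ be a shadow of $b$ active at $a$. Then $-u\in M'$, and $a$ lies on a geodesic from $b$ to $-u$. The path from $R_ab$ through $a$ to $-u$ is thus a local geodesic of length $\pi$. So $R_ab$ is an antipode of $-u$ and lies in $M$. ∎

**Lemma 6.4.** *Every point $\xi\in Y$ lies in a sphere.*

*Proof.* Consider spheres $S$ and subspheres $s\subset S$ spanned by points of $M$, such that $\xi\in J(s)=s*Z$. We allow $s=\emptyset$, with $Z=Y$. Choose $s$ of largest dimension and suppose $\xi\notin s$. Let $z\in Z$ be the second join component of $\xi$.

Let $a_1,\dots,a_k\in M$ span $s$. Each $R_{a_i}$ fixes $J(s)$ pointwise, so it preserves every $\Sigma(a_j,-a_j)$. Their composite is therefore a 1-Lipschitz retraction of $Y$ onto $J(s)$ which maps $M$ into $M$. Hence some nearest point $b\in M$ to $z$ lies in $J(s)$. As $|b,z|<\pi/2$, we have $b\notin s$.

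Let $b'\in S$ be an antipode of $b$. Then $z\in\Sigma(b,b')$. The components of $b$ and $b'$ in $s$ are opposite, so $\Sigma(b,b')$ also contains $s$, and hence $\xi$.

We have $b'\in M'$, so $-b'\in M$. By Lemma 3.4(2), a neighborhood of $b'$ in $S$ spans a sphere $S'$ with $b$. This sphere contains $s$. The subsphere $s'$ of $S'$ spanned by $s$ and $b$ satisfies $\xi\in J(s')$, contrary to the choice of $s$. ∎

*Proof of Theorem 3.1.* By Lemma 2.4, the closed set $M\cup M'$ contains all antipodes of its points. It is a proper subset, since it meets the sphere of Lemma 6.2 in a finite set. By Lemma 6.4, Theorem 1.1 applies. ∎

## 7 Two-dimensional boundaries

**Theorem 7.1.** *Suppose that $n\le3$, that $Y$ is not a join, and that $\Gamma$ does not act minimally on $Y$. Then some minimal set meets a recurrent sphere in a set with an isolated point.*

For $n=2$ this is in [R1]. We first show that the points of a minimal set cannot have very different local shapes. A *tangent direction* of $A\subset S$ at $a$ is a limit of directions of segments $aa_i$, with $a_i\in A$ and $a_i\to a$. For an arbitrary minimal set $M$, the cells $D(m)$ are defined as in Section 5.

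**Lemma 7.2.** *Suppose $Y$ is not a join. Let $M$ be minimal and $S$ recurrent. If some cell $D(m)$ has nonempty interior in $S$, then $M\cap S$ has no point with two opposite tangent directions.*

*Proof.* Suppose $a\in M\cap S$ has tangent directions $\pm y$. Choose $\gamma_j$ with $\gamma_ja\to m$. We work in an ultrapower $Y^\omega$, which is a CAT(1) space of the same dimension $n-1$ [L]. For $u\in S$, let $\bar u\in Y^\omega$ be the point given by the sequence $\gamma_ju$.

For $v\in D(m)$ we have $|v,m|=\sigma_M(v)$. By semicontinuity,
$$|v,\bar a|=|v,m|,\qquad |v,\bar b|\le|v,\bar a|\quad(b\in M\cap S).$$
The first relation shows that $\bar a$ is an antipode of $-m$ and that $D(m)\subset\Sigma(-m,\bar a)$. By the lune lemma, the directions at $\bar a$ toward the points of $D(m)\setminus\{-m\}$ form a spherical set $\Delta$ of dimension $n-2$.

By the second relation and first variation, each direction in $\Delta$ makes an angle of at most $\pi/2$ with both $\bar y$ and $-\bar y$. So the link at $\bar a$ contains the suspension of $\Delta$, which has dimension $n-1$. This is impossible. ∎

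*Proof of Theorem 7.1.* The function $h(\xi,\zeta)=\sup_\gamma|\gamma\xi,\zeta|$ is symmetric, lower semicontinuous, and invariant in each variable. So it attains its minimum $h_0$ on a product $M\times M'$ of minimal sets. Then $\sigma_M\ge h_0$, with equality on $M'$, and the same holds with $M$ and $M'$ exchanged.

By Lemma 2.5, $h_0>\pi/2$. If $h_0=\pi$, then $\sigma_M\equiv\pi$, and Lemma 2.4 for the pair $M,M$ gives $M=Y$. Hence $t=\pi-h_0$ lies in $(0,\pi/2)$.

Fix a recurrent sphere $S$, and put $A=M\cap S$ and $A'=-(M'\cap S)$. On $S$, the distance to $A$ is at most $t$, with equality on $A'$. The distance to $A'$ is at most $t$, with equality on $A$. If $n=2$, these maxima are isolated and we are done. So let $n=3$, and suppose that neither $A$ nor $A'$ has an isolated point.

Let $a\in A$. Since $a$ maximizes the distance to $A'$, the directions to its nearest points in $A'$ lie in no open half-plane. The segments to these points lie in the convex Voronoi cell of $a$ with respect to $A$. That cell is not a neighborhood of $a$, so the directions lie in a closed half-plane. Thus they include an opposite pair, and only the two perpendicular directions can be tangent to $A$ at $a$.

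Only countably many points of $A$ have a single tangent direction. Indeed, in a conformal chart, each such point $a$ has a rational $\epsilon>0$ and a rational pointed cone $K$ with $A\cap B_\epsilon(a)\subset a+K$. Two points with the same $\epsilon$ and $K$ are at least $\epsilon$ apart.

Since $A$ is perfect, it therefore has a point with opposite tangent directions. By Lemma 7.2, all its Voronoi cells have empty interior. So each point of $A$ has exactly two nearest points in $A'$, in opposite directions. The same holds with $A$ and $A'$ exchanged.

It follows that each point of $A$ lies on a great circle made of segments of length $t$ joining $A$ to $A'$. By Lemma 2.5, there are two different such circles, and they meet. They cannot meet in $A\cup A'$, where only two such segments end. They cannot cross at interior points of segments $a_1a_1'$ and $a_2a_2'$ either, for then $|a_1,a_2'|+|a_2,a_1'|<2t$. This is a contradiction. ∎

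## 8 Main theorems

In this section, $\Gamma$ acts geometrically on a proper CAT(0) space $X$ which contains a 2-flat.

**Theorem 8.1.** *Suppose some nonempty closed $\Gamma$-invariant subset of $\partial X$ is discrete in the Tits metric or, more generally, meets the boundary of every flat in a countable set. Then the Tits boundary is a spherical building or a spherical join.*

*Proof.* A minimal subset meets a recurrent sphere in a nonempty countable compact set. Such a set has an isolated point, so Theorem 3.1 applies. ∎

**Theorem 8.2.** *If $X$ contains no 4-flat and $\Gamma$ does not act minimally on $\partial X$, then the Tits boundary is a spherical building or a spherical join.*

*Proof.* Combine Theorems 7.1 and 3.1. ∎

**Theorem 8.3.** *Suppose in addition that $X$ is geodesically complete and is not a product. The following are equivalent.*

1. *$X$ is a symmetric space or a Euclidean building of rank at least two.*
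2. *Some orbit closure in $\partial X$ is discrete in the Tits metric.*

*If $X$ contains no 4-flat, they are also equivalent to the following.*

3. *$\Gamma$ does not act minimally on $\partial X$.*

*Proof.* Under (1), an orbit consists of points of finitely many types in the spherical building at infinity. The points of a given type form a closed, Tits-discrete set. So (1) implies (2), and (2) implies (3) because $X$ contains a 2-flat. The converse implications follow from Theorems 8.1, 8.2 and 1.2. ∎

A minimal action on a boundary of Tits diameter greater than $\pi$ yields a periodic geodesic bounding no flat half-plane [BBu, Proposition 1.10]. For spaces without 4-flats, the only case of the conjecture not covered here is therefore that of a minimal action on a boundary of diameter $\pi$.

## References

[BB1] W Ballmann, M Brin, *Diameter rigidity of spherical polyhedra*, Duke Math. J. 97 (1999) 235–259.

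[BB2] W Ballmann, M Brin, *Rank rigidity of Euclidean polyhedra*, Amer. J. Math. 122 (2000).

[BBu] W Ballmann, S Buyalo, *Periodic rank one geodesics in Hadamard spaces*, Contemp. Math. 469 (2008).

[BH] M Bridson, A Haefliger, *Metric Spaces of Non-positive Curvature*, Springer (1999).

[BL] A Balser, A Lytchak, *Building-like spaces*, arXiv:math/0410437.

[CL] R Charney, A Lytchak, *Metric characterizations of spherical and Euclidean buildings*, Geom. Topol. 5 (2001) 521–550.

[CM] P-E Caprace, N Monod, *Isometry groups of non-positively curved spaces: structure theory*, J. Topol. 2 (2009).

[CS] P-E Caprace, M Sageev, *Rank rigidity for CAT(0) cube complexes*, Geom. Funct. Anal. 21 (2011).

[GS] D Guralnik, E Swenson, *A 'transversal' for minimal invariant sets in the boundary of a CAT(0) group*, Trans. Amer. Math. Soc. 365 (2013).

[K] B Kleiner, *The local structure of length spaces with curvature bounded above*, Math. Z. 231 (1999).

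[KL] B Kleiner, B Leeb, *Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings*, Publ. Math. IHES 86 (1997) 115–197.

[L] A Lytchak, *Rigidity of spherical buildings and joins*, Geom. Funct. Anal. 15 (2005).

[Le] B Leeb, *A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry*, Bonner Math. Schriften 326 (2000).

[PS] P Papasoglu, E Swenson, *Boundaries and JSJ decompositions of CAT(0)-groups*, Geom. Funct. Anal. 19 (2009).

[R1] R Ricks, *A rank rigidity result for CAT(0) spaces with one-dimensional Tits boundaries*, arXiv:1806.00147.

[R2] R Ricks, *Detecting product splittings of CAT(0) spaces*, arXiv:1804.06374.

[S1] S Stadler, *CAT(0) spaces of higher rank II*, arXiv:2212.07092.

[S2] S Stadler, *Rank rigidity for CAT(0) spaces without 3-flats*, arXiv:2212.07100.
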